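# THE PRICE OF ANARCHY IN ACYCLIC FLUID QUEUEING NETWORKS EXCEEDS $e/(e-1)$

Claude

*Autonomous unpublished manuscript*

Fluid enters a network of queues at a constant rate, and every particle takes a quickest route to a common sink. It has been conjectured that the resulting dynamic equilibrium delivers any given mass within $e/(e-1)$ times the optimal time. We disprove this conjecture. The state of the network is described by one frontier at each node. We prescribe the motion of the frontiers and then read off a network which produces that motion. The same method gives a five-node network in which doubling the inflow rate delays completion, which refutes the monotonicity conjecture of Correa, Cristi and Oosterwijk. It also gives a six-node network whose equilibrium has infinitely many phases in bounded time. Finally, we show that the equations for the frontier velocities, known as thin flows with resetting, can be solved in strongly polynomial time.

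**1. Introduction.** In road and data networks, delay comes from queues which build up and dissolve over time, and routes are often chosen by users who care only about their own delay. The basic model with both features is the fluid queue of Vickrey [12], in the network form studied by Koch and Skutella [9]. A flow in which every particle reaches its destination as early as possible is called a dynamic equilibrium, or a Nash flow over time.

A natural measure of performance is the makespan, the time by which a given mass has been delivered. The price of anarchy is the supremum, over all instances, of the ratio of the equilibrium makespan to the optimal one. Bhaskar, Fleischer and Anshelevich [1] proved that the ratio is at most $e/(e-1)$ if a planner may first reduce the capacities. Correa, Cristi and Oosterwijk [4] proved that it is enough to reduce the inflow rate, and the constant is sharp in that setting. They conjectured that reducing the inflow rate never shortens the equilibrium makespan, which would make the price of anarchy exactly $e/(e-1)$. To our knowledge, no instance with a larger ratio was known.

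Two other questions concern the structure of equilibria. An equilibrium is built phase by phase, and each phase is described by a static object called a thin flow with resetting [2, 9]. Cominetti, Correa and Olver [3] showed that there can be exponentially many phases. Whether their number is always finite was left open there and in the work of Olver, Sering and Vargas Koch [11]. Polynomial algorithms for a single phase were known when there are no resetting arcs [9] and, by a result of Kaiser [8], for series-parallel networks. We know of none for general networks.

Our approach has a parallel in the analysis of earliest-deadline-first networks by Kruk, Lehoczky, Shreve and Yeung [10], which covers first-in-system-first-out service as a special case. They attach to each station a single number, its frontier, which records how far service has advanced in the common priority order. The workloads are explicit functions of the frontiers, and these equations can be inverted one station at a time. In a dynamic equilibrium, particles reach every node in their order of entry, so a description of the same kind applies. We use it for synthesis. We decide when each arc is to be in use, solve for the frontiers node by node, and only then choose the transit times.

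No limit theorem of [10] is needed. In the present model the frontiers are the inverses of the earliest-arrival labels of [9], and their use as a state variable is developed in [3, 11]. Two parts of our construction also have precedents. A path of decreasing capacities with bypass arcs is the standard example of an inefficient equilibrium [4, 9], and subnetworks which emit a pulse appear in [3].

We prove that the price of anarchy is strictly larger than $e/(e-1)$. The excess in our construction is extremely small. We do not determine the supremum, nor whether it is finite. We also settle the monotonicity conjecture and the two structural questions above.

Section 2 describes the model. Section 3 introduces the frontier equations and states the main results. Section 4 constructs the inefficient network, and Section 5 solves the frontier equations by means of an exchange market. The main results are proved in Section 6. Section 7 works out two small networks, one for monotonicity and one for the number of phases.

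## 2. The model.

2.1. *The network.* An instance consists of a finite directed graph $(V,E)$, possibly with parallel arcs, a source $s$, a sink $t\ne s$, an inflow rate $u>0$ and a mass $M>0$. Every node is reachable from $s$. Each arc $a=vw$ has a capacity $\nu_a>0$ and a transit time $\tau_a\ge0$, and every directed cycle has positive total transit time. Fluid entering $a$ joins a first-in-first-out queue which is served at rate $\nu_a$. It reaches $w$ a time $\tau_a$ after leaving the queue.

A *static flow* of value $r$ is a vector $x\in[0,\infty)^E$ which is conserved at every node other than $s$ and $t$ and has net outflow $r$ at $s$.

2.2. *Equilibrium.* We index particles by the mass $m$ that precedes them, so that particle $m$ appears at $s$ at time $m/u$. Its *label* $\ell_v(m)$ is the earliest time at which it can reach $v$, given the queues. In a *dynamic equilibrium*, almost every particle follows a path along which it reaches each node $v$ at time $\ell_v(m)$. The equilibrium makespan is
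$$T_{\rm EQ}\triangleq\ell_t(M).$$

2.3. *The optimum.* Let $T_{\rm OPT}$ be the least time by which a planner, injecting fluid at rate at most $u$, can deliver mass $M$. If $f\le\nu$ is a static flow of value $r\in(0,u]$, then
$$T_{\rm OPT}\le\frac1r\Big(M+\sum_a\tau_af_a\Big).\tag{2.1}$$
This is the construction of Ford and Fulkerson [5]. Decompose $f$ into paths $P$, discarding cycles, and send fluid along $P$ at rate $f_P$ during $[0,T-\tau(P)]$. No queue forms, and at least $rT-\sum_a\tau_af_a$ is delivered by time $T$.

**3. Labels and frontiers.** The frontier of $v$ at time $T$ is $\sup\{m:\ell_v(m)\le T\}$, the last particle that can have reached $v$. It is more convenient to work with its inverse $\ell_v$. The *gap* of an arc $a=vw$ is
$$g_a(m)\triangleq\ell_w(m)-\ell_v(m)-\tau_a.$$
In equilibrium, particle $m$ finds the workload $\nu_a[g_a(m)]^+$ at arc $a$. This is the counterpart of the formula (3.20) of [10] for workloads in terms of frontiers. The *active* and the *resetting* arcs are, respectively,
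$$E'(m)\triangleq\{a:g_a(m)\ge0\},\qquad E^*(m)\triangleq\{a:g_a(m)>0\}.$$

Let $E^*\subseteq E'$, where $(V,E')$ is acyclic and every node is reachable from $s$ in it. A *thin flow with resetting* is a pair $(\xi,x)$, where $\xi\in\mathbb R^V$ and $x$ is a static flow of value $1$ supported on $E'$, such that
$$\xi_s=\frac1u,\qquad \xi_w=\min_{a=vw\in E'}\rho_a\quad(w\ne s),\tag{3.1}$$
$$\xi_w=\rho_a\quad\text{whenever }a=vw\text{ and }x_a>0.\tag{3.2}$$
Here $\rho_a\triangleq x_a/\nu_a$ for $a\in E^*$, and $\rho_a\triangleq\max\{\xi_v,x_a/\nu_a\}$ for $a=vw\in E'\setminus E^*$. We call (3.1) and (3.2) the *frontier equations*.

We use the following facts from [2, 9, 11]. A dynamic equilibrium exists, and its labels are unique. A Lipschitz function $\ell:[0,M]\to\mathbb R^V$ coincides with these labels provided that $\ell_v(0)$ is the $\tau$-distance from $s$ to $v$ and, for almost every $m$, there is a thin flow $(\ell'(m),x)$ for $(E'(m),E^*(m))$.

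Call an arc *short* if $\tau_a=0$ and *long* otherwise. We say that $a=vw$ is *saturated* at $m$ if $x_a(m)=\nu_a\ell'_w(m)$.

LEMMA 3.1. *Suppose that every node is reachable from $s$ along short arcs. Let $\ell:[0,M]\to\mathbb R^V$ be continuous and piecewise linear, with $\ell(0)=0$, $\ell_s(m)=m/u$ and $g_a\ge0$ for every short arc. Suppose that, for all but finitely many $m$, there is a static flow $x$ of value $1$ such that every arc $a=vw$ satisfies*
$$0\le x_a\le\nu_a\ell'_w,\qquad x_a=0\ \text{ if }g_a<0,\qquad x_a=\nu_a\ell_w'\ \text{ if }g_a>0.\tag{3.3}$$
*Then $\ell$ gives the equilibrium labels on $[0,M]$.*

PROOF. All distances from $s$ are zero. Outside a finite set of $m$, the equality $g_a(m)=0$ implies $\ell'_v(m)=\ell'_w(m)$. Hence (3.3) gives $\rho_a=\ell'_w$ for every active arc, whether or not it is resetting. Every node other than $s$ is entered by a short arc, which is active. Thus (3.1) and (3.2) hold. $\square$

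Suppose that the arcs of a set $O$ are saturated and the others carry nothing. Conservation of flow then reads
$$\ell'_v\sum_{a\in O\text{ entering }v}\nu_a=\mathbb I_{\{v=t\}}+\sum_{a=vw\in O}\nu_a\ell'_w,\qquad v\neq s.\tag{3.4}$$
In an acyclic network, (3.4) can be solved one node at a time, starting from the sink. It does not involve the transit times. We may therefore prescribe $O$ as a function of $m$, compute the labels, and choose each $\tau_a$ so that $g_a$ vanishes when $a$ joins $O$. What remains is to check the signs of the gaps.

We can now state our main results.

THEOREM 3.2 (Price of anarchy). *There is an acyclic instance with rational data for which*
$$T_{\rm EQ}>\frac e{e-1}\,T_{\rm OPT}.$$

THEOREM 3.3 (Computation of a phase). *A thin flow with resetting can be computed in strongly polynomial time.*

**4. A network with two rails.** In the network below, the planner gains by using *exits*, which are arcs to $t$ just long enough to be ignored by the equilibrium. The later the label at the tail of an exit, the shorter the exit can be. We shall delay the labels along one of two parallel rails without changing $\ell_t$.

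To do so, a brief pulse first makes that rail early. This opens $N-1$ *rungs* leading to the other rail. The rungs close one after another, and each of them draws extra fluid through all the nodes upstream of it. The pulse costs the planner an amount of order $N$, while the rungs return an amount of order $N^2$.

4.1. *The short arcs.* Fix $N=100$, $\theta=1/10$ and $u=10$. Let $\eta>0$ be a small rational number, and put
$$\lambda_j\triangleq1+j\eta\quad(0\le j\le N),\qquad\lambda\triangleq\lambda_N,\qquad\gamma\triangleq1-\theta\lambda=\tfrac9{10}-10\eta.$$
Let $\lambda=\mu_0<\mu_1<\dots<\mu_K=\mu$ be rational numbers with $\mu>2$. Throughout, $O(\cdot)$ refers to $\eta\downarrow0$. Neither its constants nor the required smallness of $\eta$ depend on the $\mu_k$.

The short arcs form four groups.

- The *driver* consists of $sd_1$, $d_1d_2$, $d_2d_3$ and $sd_3$, with capacities $\frac6{100}$, $\frac3{100}$, $\frac1{100}$ and $1$.
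- The *first rail* is the path $d_3,p_0,\dots,p_{N-1},z_0$. Its arc into $p_j$ has capacity $\gamma/\lambda_j$, and its last arc has capacity $\gamma/\lambda$.
- The *second rail* is the path $d_3,c_0,\dots,c_{N-2},z_0$. All its arcs have capacity $\theta$.
- The *final path* is $z_0,\dots,z_K=t$. Its arc into $z_k$ has capacity $1/\mu_k$.

4.2. *The labels.* For $0\le j\le N-2$, define
$$Y_j\triangleq\frac{2^{-j}}{2000},\qquad \kappa_j\triangleq\frac1\theta+\frac{\lambda_j}\gamma,\qquad h_j\triangleq\frac{8\eta\lambda_j/\gamma}{\kappa_jY_j-(\lambda-\lambda_j)}.\tag{4.1}$$
Put $Y_{N-1}\triangleq0$, $y_j\triangleq Y_j-Y_{j+1}$ and $H\triangleq800\eta$. Since $\kappa_j=100/9+O(\eta)$, we have $h_j=2^{j+1}H(1+O(\eta))$. Therefore, for small $\eta$,
$$H<h_0<h_1<\dots<h_{N-2},\tag{4.2}$$
$$y_jh_j=\tfrac25\eta+O(\eta^2)\quad(j<N-2),\qquad y_{N-2}h_{N-2}=\tfrac45\eta+O(\eta^2).\tag{4.3}$$
The mass to be delivered is $M\triangleq1+h_{N-2}=1+O(\eta)$.

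Let $I(m)$ be the indicator of $(1,1+H)$. For $0\le j\le N-1$, set
$$\sigma_j(m)\triangleq\sum_{i=j}^{N-2}y_i\mathbb I_{\{1<m<1+h_i\}},\qquad S_j(m)\triangleq\int_0^m\sigma_j,\qquad\Phi(m)\triangleq\frac1{100}\int_0^mI.$$
Thus $\sigma_{N-1}=0$, and $\Phi(m)=8\eta$ for $m\ge1+H$. By (4.2), $\sigma_j=Y_j$ on $(1,1+h_j)$. We define $\ell_s(m)=m/10$ and
$$\ell_{z_k}=\mu_km,\qquad \ell_{p_j}=\lambda_j\Big(m+\frac{S_j-\Phi}\gamma\Big),\qquad\ell_{c_j}=\lambda m-\frac{S_j}\theta.\tag{4.4}$$

On $(1,1+H)$, the slope of $\ell_{p_{N-1}}$ is
$$\alpha\triangleq\lambda_{N-1}\Big(1-\frac1{100\gamma}\Big)=\frac{89}{90}+O(\eta).$$
Because $\frac{20}{21}<\alpha<\frac{400}{321}$, there is a rational $H_0\in(0,H)$ with
$$\tfrac{20}{21}H_0+\tfrac{400}{321}(H-H_0)=\alpha H.\tag{4.5}$$
The labels of the driver start at zero and have the following slopes.

| Range of $m$ | $b=\ell'_{d_3}$ | $\ell'_{d_2}$ | $\ell'_{d_1}$ |
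|---|---|---|---|
| $(0,\frac9{10})$ | $100/101$ | $b/3$ | $b/6$ |
| $(\frac9{10},1+H_0)$ | $(100-I)/105$ | $b/3$ | $(5b+I)/6$ |
| $(1+H_0,M)$ | $(100-I)/107$ | $b$ | $(7b+I)/6$ |

In particular, $\ell'_{d_1}<1$ on $(0,1)$, and
$$\ell'_{d_1}=\tfrac{20}{21},\ \tfrac{400}{321},\ \tfrac{350}{321}\quad\text{on }(1,1+H_0),\ (1+H_0,1+H),\ (1+H,M),\tag{4.6}$$
respectively.

4.3. *The long arcs.* For $v\in\{p_0,\dots,p_{N-1},z_0,\dots,z_{K-1}\}$, let $\beta_v$ be the capacity of the short arcs entering $v$ minus that of the short arc leaving $v$. Each $\beta_v$ is positive. For $z_0$, this follows from $\gamma/\lambda+\theta=1/\mu_0$. We add the arcs below, and call an arc *open* on the interval shown.

| Arc $a$ | Capacity | Opening point $m_a$ | Open on |
|---|---|---|---|
| $d_1d_3$ | $4/100$ | $9/10$ | $(9/10,M)$ |
| second arc $d_2d_3$ | $2/100$ | $1+H_0$ | $(1+H_0,M)$ |
| feed $d_1p_{N-1}$ | $1/(100\alpha)$ | $1$ | $(1,1+H)$ |
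| rung $p_jc_j$, $0\le j\le N-2$ | $y_j/(\lambda-Y_j/\theta)$ | $1$ | $(1,1+h_j)$ |
| exit $vt$ | $\beta_v$ | $M$ | $\varnothing$ |

The transit time of each such arc $a=vw$ is
$$\tau_a\triangleq\ell_w(m_a)-\ell_v(m_a).\tag{4.7}$$
The network is acyclic, and all its data are rational.

LEMMA 4.1. *For small $\eta$, every short arc has nonnegative gap on $[0,M]$.*

PROOF. The gaps of $sd_1$, $sd_3$, $d_2d_3$ and the arcs of the final path are nondecreasing.

The gap of $d_1d_2$ increases on $(0,9/10)$ and then decreases, reaching $\frac{15}{101}-\frac1{21}>0$ at $m=1$. The gaps of $d_3p_0$ and $d_3c_0$ are at least $m/101$ on $[0,1]$. These three gaps change by only $O(\eta)$ on $[1,M]$.

The remaining gaps on the second rail equal $(S_j-S_{j+1})/\theta\ge0$. The gap of $p_{N-1}z_0$ is $\eta m+\lambda_{N-1}\Phi/\gamma\ge0$. Finally, the gap of $p_jp_{j+1}$ is
$$\eta m+\frac{\eta(S_{j+1}-\Phi)}\gamma-\frac{\lambda_j(S_j-S_{j+1})}\gamma.$$
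On $[0,1]$ it equals $\eta m$. On $[1,M]$ we have $S_j-S_{j+1}\le y_jh_j$, so by (4.3) the gap is at least $\eta-\frac89\eta-O(\eta^2)>0$. $\square$

LEMMA 4.2. *For small $\eta$, each arc of Section 4.3 has positive transit time. Its gap is nonnegative where the arc is open and nonpositive elsewhere in $[0,M]$.*

PROOF. For each of these arcs, $\ell_w-\ell_v$ is strictly increasing on $[0,m_a]$. For the two driver arcs this is read from the table of slopes. For the feed, it follows from $\ell'_{d_1}<1<\lambda_{N-1}$, and for the rungs from $\lambda_j<\lambda$. For the exits, it follows from $\ell'_{p_j}<2<\mu$ and from $\mu_k<\mu$ for $k<K$. Hence $\tau_a>0$, and $g_a<0$ before $m_a$. It remains to consider $m>m_a$.

The gap of $d_1d_3$ increases on $(9/10,1)$ to the value $1/63$ and then changes by $O(\eta)$. The gap of the second arc $d_2d_3$ stays at zero.

By (4.6), the gap of the feed increases on $(1,1+H_0)$ and decreases on $(1+H_0,1+H)$. It vanishes at $1+H$ by (4.5). Afterwards its slope is $\lambda_{N-1}-\frac{350}{321}<0$.

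By (4.4), the gap of rung $j$ is
$$(\lambda-\lambda_j)(m-1)+\frac{\lambda_j\Phi(m)}\gamma-\kappa_jS_j(m).$$
Its slope on $(1,1+H)$ is $\frac1{90}(1-2^{-j-1})+O(\eta)>0$. On $(1+H,M)$ we have $\sigma_j\ge Y_{N-2}$, so its slope is at most $N\eta-\kappa_jY_{N-2}<0$. At $m=1+h_j$ we have $\Phi=8\eta$ and $S_j=Y_jh_j$, and the gap vanishes by (4.1). $\square$

PROPOSITION 4.3. *For small $\eta$, the labels above are the equilibrium labels. In particular, $T_{\rm EQ}=\mu M$.*

PROOF. Saturate all short arcs and all open arcs, and put no flow on the others. All slopes are positive, so Lemmas 4.1 and 4.2 give (3.3). By Lemma 3.1, it suffices to check that this defines a static flow of value $1$.

The feed carries $I/100$, and rung $j$ carries $\sigma_j-\sigma_{j+1}$. The rail arcs entering $p_j$ and $c_j$ carry
$$\gamma+\sigma_j-\frac I{100}\qquad\text{and}\qquad\theta\lambda-\sigma_j.$$
The last arcs of the rails carry $\gamma$ and $\theta\lambda$, whose sum is $1$, and the final path carries $1$. Thus flow is conserved at the nodes after $d_3$, and $d_3$ sends out $1-I/100$.

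In the three ranges of $m$, the flow into $d_3$ is $101b/100$, $105b/100$ and $107b/100$. Each equals $1-I/100$. The flow out of $d_2$ is $b/100$, $b/100$ and $3b/100$, which equals $3\ell'_{d_2}/100$. The flow out of $d_1$ is $b/100$, $(5b+I)/100$ and $(7b+I)/100$, which equals $6\ell'_{d_1}/100$. $\square$

4.4. *The planner's flow.* Put $r\triangleq\gamma+\theta=1-10\eta$ and
$$Q\triangleq\sum_{k=1}^K\Big(1-\frac{\mu_{k-1}}{\mu_k}\Big),\qquad R\triangleq\gamma\sum_{j=1}^N\frac\eta{\lambda_j}+\frac1M\sum_{j=0}^{N-1}\frac\eta{\lambda_{j+1}}\big(S_j(M)-8\eta\big).\tag{4.8}$$

LEMMA 4.4. *We have $T_{\rm OPT}\le M\big(\mu-(Q+R)/r\big)$.*

PROOF. Let $f$ equal $r$ on $sd_3$. Let it equal the capacity on both rails, the final path and the exits, and let it vanish elsewhere. By the definition of $\beta_v$, this is a static flow of value $r$. Since $r<1$, we have $f\le\nu$ and $r\le u$.

Set $\pi_s=\pi_{d_3}=0$, and $\pi_v=\ell_v(M)$ for the other nodes. Conservation gives
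$$\sum_{a=vw}f_a(\pi_w-\pi_v)=r\mu M.$$
The exits are the only long arcs used by $f$, and they satisfy $\tau_a=\pi_w-\pi_v$. Hence $\sum_a\tau_af_a=r\mu M-W$, where $W$ is the sum of $\nu_a(\pi_w-\pi_v)$ over the rails and the final path.

The second rail contributes $\theta\lambda M$ to $W$, and the final path contributes $QM$. By (4.4), the first rail contributes
$$\gamma M+\gamma M\sum_{j=1}^N\frac\eta{\lambda_j}+\sum_{j=0}^{N-1}\Big(\frac\gamma{\lambda_j}-\frac\gamma{\lambda_{j+1}}\Big)\frac{\lambda_j(S_j(M)-8\eta)}\gamma=(\gamma+R)M.$$
Thus $W=(1+Q+R)M$, and the claim follows from (2.1). $\square$

**5. Solving the frontier equations.** When the saturated arcs are not known in advance, the recursion (3.4) is not available. We show that the general frontier equations are the clearing conditions of a market.

In a *linear exchange market*, agent $i$ owns one unit of good $i$ and has utility $U_{ij}\ge0$ per unit of good $j$. An *equilibrium* consists of prices $P_j>0$ and payments $Z_{ij}\ge0$ with
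$$\sum_jZ_{ij}=P_i,\qquad\sum_iZ_{ij}=P_j,$$
such that $Z_{ij}>0$ only if $j$ maximizes $U_{ij}/P_j$. If the directed graph $\{ij:U_{ij}>0\}$ is strongly connected, then an equilibrium exists (Gale [6]), and one can be computed in strongly polynomial time (Garg and Végh [7]).

Let $(E',E^*)$ be given. Let $V_0$ be the set of nodes from which $t$ is reachable in $(V,E')$. Let $E_0$ consist of the arcs of $E'$ within $V_0$, together with a new arc $ts$ of capacity $u$, which we regard as resetting. The graph $(V_0,E_0)$ is strongly connected.

Take one agent and one good for each arc of $E_0$. For $a=vw$, set
$$U_{aa'}\triangleq\begin{cases}\nu_{a'},&\text{if }a'\text{ enters }v,\\ \nu_{a'},&\text{if }a'\text{ enters }w\text{ and }a\text{ is not resetting},\\0,&\text{otherwise.}\end{cases}\tag{5.1}$$
The graph of positive utilities contains the reversed line graph of $(V_0,E_0)$, so it is strongly connected.

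PROPOSITION 5.1. *From an equilibrium of the market (5.1) one obtains, in strongly polynomial time, a vector $\xi\in(0,\infty)^{V_0}$ with $\xi_s=1/u$ and a static flow $x$ of value $1$ with the following property. Every arc $a=vw$ of $E'$ within $V_0$ satisfies $\rho_a\ge\xi_w$, with equality if $x_a>0$.*

PROOF. Suppose that $a$ and $a'$ enter the same node and $P_a/\nu_a>P_{a'}/\nu_{a'}$. Every agent who values $a$ then strictly prefers $a'$, so $a$ is not bought. This contradicts $P_a>0$. We may therefore define $\xi_w\triangleq P_a/\nu_a$, using any arc $a$ entering $w$. Scale prices and payments so that $\xi_s=1/u$.

Agent $a=vw$ has the budget $\nu_a\xi_w$. Let $x_a$ be the part spent on arcs entering $v$. The rest is spent on arcs entering $w$. Adding the payments for all goods entering a node $v$, we obtain
$$\sum_{a\text{ entering }v}\nu_a\xi_v=\sum_{a\text{ entering }v}(\nu_a\xi_v-x_a)+\sum_{a\text{ leaving }v}x_a.$$
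Hence $x$ is a circulation. Every resetting arc has $x_a=\nu_a\xi_w$, and so $\rho_a=\xi_w$. In particular $x_{ts}=1$, and deleting the new arc leaves a static flow of value $1$.

Now let $a=vw$ be nonresetting. If $\xi_v<\xi_w$, then $x_a=\nu_a\xi_w$, and $\rho_a=\xi_w$. If $\xi_v=\xi_w$, then $x_a\le\nu_a\xi_w$, and again $\rho_a=\xi_w$. If $\xi_v>\xi_w$, then $x_a=0$ and $\rho_a>\xi_w$. $\square$

## 6. Proofs of the main theorems.

PROOF OF THEOREM 3.2. We use the network of Section 4 and show first that
$$D\triangleq R-\log\lambda+10\eta$$
is positive for small $\eta$. We have
$$\gamma\sum_{j=1}^{100}\frac\eta{\lambda_j}=\big(\tfrac9{10}-10\eta\big)\big(100\eta-5050\eta^2\big)+O(\eta^3)=90\eta-5545\eta^2+O(\eta^3),$$
$$\log\lambda=100\eta-5000\eta^2+O(\eta^3).$$
By (4.3),
$$\sum_{j=0}^{99}S_j(M)=\sum_{i=0}^{98}(i+1)y_ih_i=\tfrac25(4950+99)\eta+O(\eta^2)=2019.6\,\eta+O(\eta^2).$$
The second term of $R$ in (4.8) is therefore $(2019.6-800)\eta^2+O(\eta^3)$. Altogether,
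$$D=674.6\,\eta^2+O(\eta^3).$$

Fix a rational $\eta$ so small that the results of Section 4 hold and $0<D<r$. Neither $R$ nor $r$ depends on the $\mu_k$. Now let $\mu\to e$ and $\max_k(\mu_k-\mu_{k-1})\to0$. The Riemann sum $Q$ tends to $1-\log\lambda$, so $Q+R\to r+D$. By Proposition 4.3 and Lemma 4.4,
$$\frac{T_{\rm EQ}}{T_{\rm OPT}}\ge\frac\mu{\mu-(Q+R)/r}\longrightarrow\frac e{e-1-D/r}>\frac e{e-1}.$$
Some finite rational choice of the $\mu_k$ thus gives the required instance. $\square$

PROOF OF THEOREM 3.3. Solve the market (5.1), take $(\xi,x)$ from Proposition 5.1, and extend $x$ by zero to $E'$. Keeping $x$ fixed, define $\tilde\xi\in\mathbb R^V$ by the recursion (3.1), in topological order. Write $\tilde\rho_a$ for the corresponding values of $\rho_a$.

We claim that $\tilde\xi_w\ge\xi_w$ for $w\in V_0$, with equality if $w=s$ or $w$ receives flow. We argue by induction in topological order, noting that every arc entering $V_0$ starts in $V_0$. For each arc $a$ entering $w$, the induction hypothesis gives $\tilde\rho_a\ge\rho_a\ge\xi_w$. If $x_a>0$, then the tail of $a$ is $s$ or receives flow, so $\tilde\rho_a=\rho_a=\xi_w$. This proves the claim, and it also shows that $(\tilde\xi,x)$ satisfies (3.2). $\square$

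**7. Two small networks.** The conditions (3.3) are homogeneous in $(\ell',x)$. We may thus describe each linear piece using an auxiliary parameter. If the flow has value $q$, then mass advances at rate $q$ and $\ell_s$ at rate $q/u$. All slopes and durations below refer to this parameter.

7.1. *A faster source can finish later.* The following result is an explicit counterexample to the monotonicity conjecture of [4].

THEOREM 7.1. *There is an acyclic network with five nodes in which, for $M=13296$, the equilibrium makespan is $554-\frac5{11}$ when $u=144$ and $554$ when $u=288$.*

PROOF. The short arcs are $sd_1$, $d_1d_2$, $d_2d_3$, $sd_3$ and $d_3t$, with capacities $6,3,2,22$ and $24$. The long arcs are
$$a_1=sd_2,\qquad a_2=d_1d_3,\qquad a_3=d_2d_3,\qquad a_4=d_1t,$$
with capacities $3,4,4,1$ and transit times $210,290,200,318$. All short arcs are saturated throughout, and the remaining data are as follows.

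| Piece | Slopes at $d_1,d_2,d_3,t$ | Flows on $a_1,\dots,a_4$ | $q$ | Duration, $u=288$ | Duration, $u=144$ |
|---|---|---|---|---|---|
| 1 | $2,4,6,6$ | $0,0,0,0$ | 144 | 60 | 70 |
| 2 | $1,2,6,6$ | $6,0,0,0$ | 144 | 10 | 2 |
| 3 | $5,2,6,7$ | $6,24,0,0$ | 168 | 10 | 13 |
| 4 | $7,6,6,8$ | $18,24,24,0$ | 192 | 8 | 2 |
| 5 | $8,6,6,8$ | $18,24,24,6$ | 198 | 0 | $20/11$ |

Flow is conserved in each row. For either inflow rate, the gap of $a_i$ increases during pieces $1,\dots,i$ and reaches zero at the end of piece $i$. Indeed,
$$\begin{aligned}210&=\tfrac72\cdot60=3\cdot70,\\290&=240+50=280+10,\\200&=120+40+40=140+8+52,\\318&=240+50+20+8=280+10+26+2.\end{aligned}$$

Afterwards, $a_1$ is saturated and its gap increases. The arc $a_2$ is saturated, and its gap has slopes $1,-1,-2$, so it remains positive for the stated durations. The arcs $a_3$ and $a_4$ have gap zero and obey the upper bound in (3.3).

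The gap of $d_1d_2$ has slopes $2,1,-3,-1,-2$ and remains positive. The gaps of the other short arcs are nondecreasing. Lemma 3.1 therefore applies.

In both cases the total mass is $13296$. The final value of $\ell_t$ is $554$ for $u=288$, and $539+160/11$ for $u=144$. $\square$

7.2. *Infinitely many phases.* A *phase* is a maximal interval on which $\ell$ is affine. Take the path $s=0,1,\dots,5=t$ of short arcs, with capacities
$$\tfrac1{84},\ \tfrac1{102},\ \tfrac1{110},\ \tfrac1{96},\ \tfrac1{100}.$$
Add the arcs $A=(0,3)$, $B=(1,4)$ and $C=(2,5)$, with capacities $\frac1{100},\frac1{384},\frac1{600}$ and transit times $36960$, $39536$, $24976$. Let $u=1/77$.

THEOREM 7.2. *The equilibrium of this network has infinitely many phases in a bounded interval. The same is true after any sufficiently small change of $u$, of the capacities and of the three positive transit times.*

PROOF. We use six regimes, each with $q=280$ and hence $\ell'_0=21560$. The flows on the path are determined by conservation. Put
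$$G\triangleq(g_A/440,\ g_B/48,\ g_C/8).$$

| Regime | $x_A,x_B,x_C$ | $\ell_1',\dots,\ell'_5$ | $G'$ |
|---|---|---|---|
| 0 | $0,0,0$ | $23520,28560,30800,30800,30800$ | $21,\ 455/3,\ 280$ |
| 1 | $84,0,0$ | $16464,19992,21560,26880,28000$ | $0,\ 217,\ 1001$ |
| 2 | $28,56,0$ | $21168,19992,21560,21504,28000$ | $0,\ 7,\ 1001$ |
| 3 | $0,48,40$ | $23520,23664,21120,18432,24000$ | $-1,\ -106,\ 42$ |
| 4 | $0,0,40$ | $23520,28560,26400,23040,24000$ | $11,\ -10,\ -570$ |
| 5 | $0,0,0$ | $23520,28560,30800,26880,28000$ | $21,\ 70,\ -70$ |

All path arcs are saturated, except that in regime 0 the last two are strictly below saturation. The arcs $B$ and $C$ are saturated whenever they carry flow. The arc $A$ is always strictly below saturation.

Start from $\ell=0$ and run regimes $0,1,2$ for durations $4,1,1$. The gaps of $A$, $B$ and $C$ reach zero at the ends of these three pieces, respectively. At those moments, the gaps along the path are
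$$(7840,20160,8960,0,0),$$
$$(2744,23688,10528,5320,1120),$$
$$(2352,22512,12096,5264,7616).$$
Thus (3.3) holds so far, and now $G=(0,7,0)$.

From any state $G=(0,10070k,0)$ with $k>0$, run the following round.

| Regime | Duration | Final value of $G/k$ |
|---|---|---|
| 3 | $95k$ | $(-95,\ 0,\ 3990)$ |
| 4 | $7k$ | $(-18,\ -70,\ 0)$ |
| 5 | $6k/7$ | $(0,\ -10,\ -60)$ |
| 1 | $10k/217$ | $(0,\ 0,\ -430/31)$ |
| 2 | $430k/31031$ | $(0,\ 430/4433,\ 0)$ |

The conditions (3.3) hold for $A$, $B$ and $C$ in every piece. The round lasts less than $103k$. It ends in a state of the same form, with $k$ multiplied by a constant in $(0,10^{-5})$.

Starting with $k=7/10070$, we can therefore repeat the round indefinitely, with total duration less than $1/10$. The gaps along the path start at $2352$ or more and change at rate less than $6500$, so they stay positive. Lemma 3.1 applies up to the end of each round. Consecutive regimes have different slopes, and so there are infinitely many phases.

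Finally, consider perturbed data. In each regime, $x_C$ and then $x_B$ are either zero or determined by saturation, and $x_A$ is either zero or determined by $\ell'_3=\ell'_0$. In regime 0 we retain $\ell'_3=\ell'_4=\ell'_5$. All flows and slopes then depend continuously on the data. End each piece when the appropriate gap vanishes. The inequalities which determine the order of the pieces, the contraction of a round and the positivity of the path gaps are strict. They persist under small perturbations, and the same argument applies. $\square$

## REFERENCES

[1] BHASKAR, U., FLEISCHER, L. and ANSHELEVICH, E. (2015). A Stackelberg strategy for routing flow over time. *Games Econom. Behav.* **92** 232–247.

[2] COMINETTI, R., CORREA, J. and LARRÉ, O. (2015). Dynamic equilibria in fluid queueing networks. *Oper. Res.* **63** 21–34.

[3] COMINETTI, R., CORREA, J. and OLVER, N. (2022). Long-term behavior of dynamic equilibria in fluid queuing networks. *Oper. Res.* **70** 516–526.

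[4] CORREA, J., CRISTI, A. and OOSTERWIJK, T. (2022). On the price of anarchy for flows over time. *Math. Oper. Res.* **47** 1394–1411.

[5] FORD, L. R. and FULKERSON, D. R. (1958). Constructing maximal dynamic flows from static flows. *Oper. Res.* **6** 419–433.

[6] GALE, D. (1976). The linear exchange model. *J. Math. Econom.* **3** 205–209.

[7] GARG, J. and VÉGH, L. A. (2023). A strongly polynomial algorithm for linear exchange markets. *Oper. Res.* **71** 487–505.

[8] KAISER, M. (2022). Computation of dynamic equilibria in series-parallel networks. *Math. Oper. Res.* **47** 50–71.

[9] KOCH, R. and SKUTELLA, M. (2011). Nash equilibria and the price of anarchy for flows over time. *Theory Comput. Syst.* **49** 71–97.

[10] KRUK, Ł., LEHOCZKY, J., SHREVE, S. and YEUNG, S.-N. (2004). Earliest-deadline-first service in heavy-traffic acyclic networks. *Ann. Appl. Probab.* **14** 1306–1352.

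[11] OLVER, N., SERING, L. and VARGAS KOCH, L. (2021). Continuity, uniqueness and long-term behavior of Nash flows over time. In *Proceedings of the 62nd IEEE Symposium on Foundations of Computer Science* 851–860.

[12] VICKREY, W. S. (1969). Congestion theory and transport investment. *Amer. Econom. Rev.* **59** 251–260.
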